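\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dotprod}[2]{\langle#1,#2\rangle}
\newcommand{\mob}{\operatorname{M\ddot{o}b}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Walks and primes]{Walks on $\SL(n,\Z)$ -- a local limit theorem and a prime number theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

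\begin{abstract}
Let $g_N$ be a product of $N$ independent random elementary matrices in
$\SL(n,\Z)$. Property $T$ makes $g_N$ equidistribute modulo $q$ at a
rate independent of $q$, and sieve methods turn this into upper bounds
and almost primes.

Here we determine the distribution of the entries at the level of
individual integers. If $n$ is large in terms of $k$, then $k$ entries
of a column of $g_N$ are locally distributed, in total variation, like
$k$ coordinates of a uniformly random primitive vector. The same holds
for every symmetric walk which reaches all congruence quotients and
whose Furstenberg entropy is large enough compared with its Lyapunov
exponent $\lambda$.

As an application, we show that the $k$ entries are simultaneously prime
with probability asymptotic to $\zeta(n)/(\lambda N)^k$. We also obtain
the Hardy--Littlewood asymptotics for linear forms in the entries, and
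cancellation of the M\"obius function along the walk.
\end{abstract}
\maketitle

\section*{Introduction}

Our setting is the basic case of the one studied by Rivin
\cite{rivin,rirred} and Kowalski \cite{kowbook}.

Let $\mu$ be a symmetric probability measure on $\SL(n,\Z)$, $n\ge3$,
with finite support $S$. Call $\mu$ \emph{admissible} if the group
generated by $S$ maps onto $\SL(n,\Z/q\Z)$ for every $q$. The standard
example is the uniform measure $\mu_n$ on the elementary matrices
$I\pm E_{ij}$, $i\ne j$.

Next, let $s_1,s_2,\dots$ be independent with law $\mu$, and put
$g_N=s_1\cdots s_N$. The norm of $g_N$ grows like $e^{\lambda N}$, where
$\lambda>0$ is the top Lyapunov exponent.

Lastly, fix $k\ge1$, and let $z=(z_1,\dots,z_k)$ be the first $k$ entries
of the first column of $g_N$. We want to know what kind of integers
these are. Their residues are governed by the following result.

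\begin{thma}[\cite{rivin,bv}]
If $\mu$ is admissible, there is a $\rho<1$ such that
$\|\sum_s\mu(s)\pi(s)\|\le\rho$ for every $q$ and every nontrivial
irreducible unitary representation $\pi$ of $\SL(n,\Z/q\Z)$.
\end{thma}

For $\mu_n$ this is a case of Rivin's Theorem B. In general it follows
from the theorem of Bourgain and Varj\'u \cite{bv} that the congruence
quotients of a finitely generated Zariski dense subgroup of $\SL(n,\Z)$
are expanders. One applies it to the group generated by $S^{-1}S$, which
has index at most two in $\langle S\rangle$, and so still maps onto the
perfect groups $\SL(n,\Z/q\Z)$.

Theorem A is the input of the sieve on groups. The large sieve shows
that an entry is rarely a square, and that the characteristic polynomial
is rarely reducible \cite{rivin,kowbook}. The affine sieve of Bourgain,
Gamburd and Sarnak \cite{bgs,sgs} produces almost primes, and upper
bounds for primes; see \cite{kowsurvey} for the random walk version. But
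these methods use only congruences, to moduli $e^{cN}$ with $c$ small,
and the parity problem prevents them from counting primes. Primes have
been obtained when matrices are ordered by norm, in the full lattice
\cite{ns} or in subgroups and semigroups of $\SL(2,\Z)$ of nearly maximal
growth \cite{bk1,bk2}. We know of no asymptotic formula for primes along
a random walk on a non-amenable matrix group. We prove the following.

\begin{thmb}
For every $k$ there is an $n_0(k)$ such that, for $n\ge n_0(k)$ and
$\mu=\mu_n$,
\[
\Prob\bigl(|z_1|,\dots,|z_k|\text{ are all prime}\bigr)\sim
\frac{\zeta(n)}{(\lambda N)^k}\qquad(N\to\infty).
\]
More generally, for any nonzero, pairwise non-proportional linear forms
$\psi_1,\dots,\psi_t:\Z^k\to\Z$,
\[
\Prob\bigl(|\psi_1(z)|,\dots,|\psi_t(z)|\text{ are all prime}\bigr)=
\frac{\zeta(n)\prod_p\beta_p+o(1)}{(\lambda N)^t},
\]
where $\beta_p=(1-1/p)^{-t}p^{-k}\,
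\#\{m\in\mathbb F_p^k:\psi_1(m)\cdots\psi_t(m)\neq0\}$.
\end{thmb}

The reason is a local limit theorem. For $m\in\Z^k$ put
\[
\Sing(m)=\zeta(n)\prod_{p\mid m}(1-p^{k-n}),
\]
where $p\mid m$ means that $p$ divides every coordinate. This is the
relative density of primitive vectors of $\Z^n$ beginning with $m$. Write
$h_k(\mu)$ for the Furstenberg entropy of $\mu$ on the Grassmannian of
$k$-planes (see Section \ref{products}), and $\mu^*$ for the image of
$\mu$ under transposition. A \emph{cube of side $H$} is a translate of
$\{1,\dots,H\}^k$ in $\Z^k$.

\begin{thmc}
Let $n\ge k+3$, let $\mu$ be admissible, and suppose that
\begin{equation}
\label{crit}
h_k(\mu^*)+\tfrac13h_1(\mu)>k(n+4)\lambda.\tag{$*$}
\end{equation}
For every $A>0$ there is a $C$ with the following property. Let
$\mathcal I$ be any family of disjoint cubes $I$, whose sides satisfy
$N^C\le H(I)\le N^{-C}\min_{m\in I}|m|$. Then
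\[
\sum_{I\in\mathcal I}\sum_{m\in I}
\left|\Prob(z=m)-\Sing(m)\frac{\Prob(z\in I)}{|I|}\right|=O(N^{-A}),
\]
uniformly in $\mathcal I$. Moreover, both formulas of Theorem B hold for
$\mu$.
\end{thmc}

Since $|z|$ is about $e^{\lambda N}$, this says that on cubes of relative
size $(\log|z|)^{-C}$ the law of $z$ has no structure other than
primitivity. The known local limit theorems for matrix products (see
\cite{bq,gqx}) concern logarithms of norms, and do not see individual
integers. Theorem B follows from Theorem C together with:

\begin{thmd}
As $n\to\infty$ with $k$ fixed, the measures $\mu_n=\mu_n^*$ satisfy
$n\lambda\to1/2$ and $\liminf h_k(\mu_n)\ge k/2$. In particular
\eqref{crit} holds for all large $n$.
\end{thmd}

The paper is organized as follows. Section \ref{congr} extends Theorem A
to walks carrying weights, and Section \ref{products} collects what we
need about matrix products. In Section \ref{nonconc} we discard a few
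words, and show that the others do not concentrate. In Sections
\ref{minor} and \ref{major} we prove the local limit theorem by the
circle method. Section \ref{elementary} proves Theorem D, and Section
\ref{primes} contains the applications to primes.

Several ideas are borrowed. Cutting a matrix product in two, so as to get
a bilinear exponential sum, is the method of Bourgain and Kontorovich
\cite{bk1,bk2}. Counting primes in a sparse set by means of the $L^1$
norm of its Fourier transform goes back to work on digits; see
\cite{maynard}. Fourier decay for linear walks, with an unspecified small
exponent, is the subject of \cite{bflm}; we need an exponent larger than
$2k$. Lemma \ref{chain} is a form of the avalanche principle \cite{gs}.
Section \ref{elementary} is modelled on the Fourier analysis of Kac's
model of a gas \cite{mckean,gtw}.

We write $e(x)=e^{2\pi ix}$, and $\mob$ for the M\"obius function. The
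symbol $\|\cdot\|$ denotes the operator norm of a matrix, and
$\|\cdot\|_{\mathbb T}$ the sup-distance to the integer lattice.

\section{Fourier transform on congruence quotients}
\label{congr}

A \emph{word} $w$ is a finite sequence of letters from $S$. Its length is
$\ell(w)$, and we use the same symbol for a word and for its product. We
will often cut $(s_1,\dots,s_N)$ into consecutive \emph{blocks}
$B_1,\dots,B_J$, and then $B_0$ and $B_{J+1}$ denote the empty word. A
\emph{local weight} is a product $U=\prod_{i=1}^JU_i(B_i,B_{i+1})$ with
$|U_i|\le1$. Such weights cannot detect congruences:

\begin{lemma}
\label{weights}
Suppose that every block has length at least $b$, where $\rho^b\le1/16$.
Let $U$ be a local weight, and let $F$ be a function on $\SL(n,\Z/q\Z)$
with $|F|\le1$ and mean $\bar F$. Then
\[
\bigl|\E[U\,F(g_N)]-\bar F\,\E[U]\bigr|\le q^{n^2}(3/4)^{\lfloor J/2\rfloor}.
\]
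\end{lemma}

\begin{proof}
Let $\pi$ be a nontrivial irreducible representation. Its dimension
$d_\pi$ is at least $2$, because the group is perfect. For unit vectors
$v,v'$, the function $|\dotprod{\pi(g)v}{v'}|^2$ is a matrix coefficient
of $\pi\otimes\bar\pi$ with mean $1/d_\pi$. By Theorem A,
\[
\E|\dotprod{\pi(B_i)v}{v'}|^2\le1/2+\rho^b\le9/16.
\]
So $\|\E[u(B_i)\pi(B_i)]\|\le3/4$ for every function $u$ with $|u|\le1$.
Once the odd blocks are fixed, $U$ is a product of functions of single
even blocks, and hence $\|\E[U\pi(g_N)]\|\le(3/4)^{\lfloor J/2\rfloor}$.
By Fourier inversion, $F-\bar F=\sum_{\pi\neq1}d_\pi\tr(F_\pi\pi(\cdot))$
with $\|F_\pi\|\le1$. Finally, $\sum d_\pi^2\le q^{n^2}$.
\end{proof}

\section{Some remarks on random matrix products}
\label{products}

For background the reader may consult \cite[Chapters 4 and 10]{bq}. Let
$\Gr_k$ be the Grassmannian of $k$-planes in $\R^n$, and let $V_0$ be the
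span of $e_1,\dots,e_k$. We represent $V\in\Gr_k$ by a vector
$v\in\Lambda^k\R^n$, and let $d(V,V')$ be the sine of the angle between
the representing vectors. A nonzero vector of $\R^n$ will also stand for
the line it spans.

The support of an admissible $\mu$ generates a Zariski dense group, since
a proper subvariety has too few points modulo large primes. We use three
classical consequences, due to Furstenberg, Guivarc'h--Raugi and
Gol'dsheid--Margulis. There is a unique stationary probability measure
$\nu$ on $\Gr_k$. The two largest Lyapunov exponents $\lambda'$,
$\lambda''$ on $\Lambda^k\R^n$ are distinct. And
$\lambda'=\iint\log(|sv|/|v|)\,d\mu\,d\nu$. The measure $\mu^*$ is also
admissible, and has the same $\lambda$.

For a continuous function $\Psi$ on $S\times\Gr_k$ and a word
$w=(s_1,\dots,s_\ell)$, put
\[
\bar\Psi=\iint\Psi\,d\mu\,d\nu,\qquad
\Psi(w,V)=\sum_{i=1}^\ell\Psi(s_i,s_{i+1}\cdots s_\ell V).
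\]
A \emph{decoder} is a continuous function $r:S\times\Gr_k\to(0,1]$ with
$\sum_sr(s,W)=1$ for all $W$. It is a guess for the last letter applied,
given the present position. Set
\begin{equation}
\label{entropy}
\Psi_r(s,V)=\log\frac{r(s,sV)}{\mu(s)},\qquad h_k(\mu)=\sup_r\bar\Psi_r.
\end{equation}
The best measurable guess is the conditional law of $s$ given $sV$.
Approximating it by continuous ones shows that $h_k(\mu)$ is the usual
Furstenberg entropy. Only the definition \eqref{entropy} will be used.

\begin{lemma}
\label{decode}
For any $W\in\Gr_k$, any real $a$, and a random word $w$ of given length,
$\Prob(\Psi_r(w,w^{-1}W)\ge a)\le e^{-a}$.
\end{lemma}

\begin{proof}
We have
\[
\E\, e^{\Psi_r(w,w^{-1}W)}=\sum_{s_1,\dots,s_\ell}\prod_{i=1}^\ell
r(s_i,s_{i-1}^{-1}\cdots s_1^{-1}W)=1,
\]
as one sees by summing over $s_\ell$, then over $s_{\ell-1}$, and so on.
\end{proof}

\begin{lemma}
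\label{block}
Fix a decoder $r$ and $\eps>0$. There are $\kappa,c>0$ such that for all
large $b$, all $\ell\in[b,2b]$ and all $V\in\Gr_k$, a random word $w$ of
length $\ell$ has the following properties with probability at least
$1-e^{-cb}$.
\begin{enumerate}
\item $\|w\|,\|w^{-1}\|\le e^{(\lambda+\eps)\ell}$.
\item Whenever $d(V',V)\le e^{-\kappa b}$, we have
$d(wV',wV_0)\le e^{-\kappa b}$ and
$\Psi_r(w,V')\ge(\bar\Psi_r-\eps)\ell$.
\item If $k=1$ and $v\in V$ is a unit vector, then
$|wv|\ge e^{(\lambda-\eps)\ell}$ and $|wv|\ge e^{-\kappa b/2}\|w\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=(\lambda'-\lambda'')/2$ and
$\eta=\min(\kappa,\eps)/10$. Let $w_i$ consist of the last $i$ letters of
$w$. Since $\nu$ is unique, for continuous $\Psi$ the expectation of
$\Psi(w_L,V)/L$ tends to $\bar\Psi$ uniformly in $V$ as $L\to\infty$.
Apply Azuma's inequality to consecutive groups of $L$ letters, with $L$
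large and fixed. This gives
\[
\max_{i\le\ell}|\Psi(w_i,V)-i\bar\Psi|\le\eta b
\]
outside an event of probability exponentially small in $b$, uniformly in
$V$. In the same way, by submultiplicativity, the norms of the $w_i$ in
any fixed linear representation exceed their Lyapunov growth by a factor
of at most $e^{\eta b}$. This gives (1), because $w^{-1}$ has the same
law as $w$.

Let $v,v_0$ be unit vectors representing $V,V_0$. For the action on
$\Lambda^k\R^n$ we may now assume that, for all $i\le\ell$,
\[
|w_iv|,|w_iv_0|\ge e^{\lambda'i-\eta b},\quad
\|w_i\|\le e^{\lambda'i+\eta b},\quad
\|\Lambda^2w\|\le e^{(\lambda'+\lambda'')\ell+\eta b},
\]
and that $\Psi_r(w,V)\ge\bar\Psi_r\ell-\eta b$. This gives (3). If $V'$
is as in (2), it has a unit representative with
$|v'-v|\le2e^{-\kappa b}$, and then
$|w_iv'-w_iv|\le2e^{(2\eta-\kappa)b}|w_iv|$. So the paths of $V$ and $V'$
are uniformly close, and the bound for $\Psi_r(w,V')$ follows from
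uniform continuity. Also
\[
d(wV',wV_0)\le\frac{\|\Lambda^2w\|}{|wv'|\,|wv_0|}
\le2e^{-2\kappa\ell+3\eta b}\le e^{-\kappa b}.\qedhere
\]
\end{proof}

\section{Non-concentration estimates}
\label{nonconc}

In Sections \ref{nonconc}--\ref{major} we fix $A>0$ and a sufficiently
small $\eps>0$, and take $N$ large. Put
\[
\lambda_\pm=\lambda\pm2\eps,\qquad h=h_1(\mu),\qquad h^*=h_k(\mu^*).
\]
Choose a decoder for $\mu$ on lines, and one for $\mu^*$ on $k$-planes,
whose functions $\Psi,\Psi^*$ satisfy $\bar\Psi\ge h-\eps$ and
$\bar\Psi^*\ge h^*-\eps$. The transpose $w^*$ of a word is obtained by
transposing its letters and reversing their order.

Let $b=\lceil C_0\log N\rceil$, with $C_0$ large, and cut
$(s_1,\dots,s_N)$ into blocks $B_1,\dots,B_J$ of lengths in $[b,2b]$.
Call $B_i$ \emph{right good} if it satisfies the conclusions of Lemma
\ref{block} for $\mu$ on lines, with $V=B_{i+1}e_1$. Call it \emph{left
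good} if $B_i^*$ satisfies them for $\mu^*$ on $k$-planes, with
$V=B_{i-1}^*V_0$. The whole word is \emph{good} if every block is both.
As the blocks are independent, for $C_0$ large
\begin{equation}
\label{bad}
\Prob(\text{the word is not good})\le N^{-A}.
\end{equation}
It is important that each condition involves only two adjacent blocks.

From now on $x\lesssim y$ means that $x\le N^Cy$, with $C$ depending only
on $\mu,k,\eps,C_0$. In particular $e^{O(b)}\lesssim1$.

Let $\mathcal R_j$ be the event that $B_j,\dots,B_J$ are right good, and
put
\[
y_i=B_i\cdots B_Je_1,\qquad u_i=\frac{B_ie_1}{|B_ie_1|},\qquad
c_i=\dotprod{B_iu_{i+1}}{u_i}.
\]
Thus $y_1$ is the first column of $g_N$. Below, $\kappa$ is the constant
of Lemma \ref{block} for lines, and we take $C_0\ge4/\kappa$.

\begin{lemma}
\label{chain}
On $\mathcal R_j$ we have, for all $i\ge j$,
\begin{gather*}
\Psi(B_i,y_{i+1})\ge(h-2\eps)\ell(B_i),\qquad
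e^{\lambda_-\ell(B_i)}\le|c_i|\le e^{\lambda_+\ell(B_i)},\\
y_i=c_i\cdots c_J\bigl(u_i+O(Ne^{-\kappa b/2})\bigr).
\end{gather*}
If $B_1,\dots,B_{j-1}$ are left good and $w=B_1\cdots B_{j-1}$, then
$\Psi^*(w^*,V_0)\ge(h^*-2\eps)\ell(w)$.
\end{lemma}

\begin{proof}
By Lemma \ref{block}(2) and downward induction,
$d(y_i,u_i)\le e^{-\kappa b}$, and the bound for $\Psi$ follows. The same
induction, run from the left, gives the bound for $\Psi^*$.

By (2) again, $|B_iu_{i+1}|/2\le|c_i|\le|B_iu_{i+1}|$, so (1) and (3)
give the bounds for $c_i$. Write $y_i=t_i(u_i+\xi_i)$ with
$\xi_i\perp u_i$. Then $|\xi_i|\le2e^{-\kappa b}$, and (3) gives
$|B_i\xi_{i+1}|\ll e^{-\kappa b/2}|c_i|$. Hence
$t_i=t_{i+1}c_i(1+O(e^{-\kappa b/2}))$, and $t_{J+1}=1$.
\end{proof}

For a good word, $y_1$ is one of $O(e^{n\lambda_+N})$ integer vectors. By
Lemmas \ref{decode} and \ref{chain}, each of them is reached by good
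words with probability at most $e^{-(h-2\eps)N}$. Letting $\eps\to0$, and
arguing in the same way with $k$ columns of $g_N^*$, we recover the known
inequalities
\begin{equation}
\label{upper}
h\le n\lambda,\qquad h^*\le kn\lambda.
\end{equation}

\begin{lemma}
\label{spread}
Let $0\le\ell\le\ell(B_j\cdots B_J)$, and let $y'\in\Z^n$ be nonzero.
Each of the following events has probability
$\lesssim e^{-(h-3\eps)\ell}$:
\begin{enumerate}
\item $\mathcal R_j$ holds and $y_j\equiv y'\pmod q$, where
$q\ge e^{\lambda_+\ell}$ is given;
\item $\mathcal R_j$ holds and $|y_j-y'|\le e^{-2\lambda_+\ell}|y_j|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_1$ be a large constant. The claim is trivial if
$\ell\le(C_1+4)b$. Otherwise, a suitable run of whole blocks, at either
end of $B_j\cdots B_J$, has length
$\ell'\in[\ell-(C_1+2)b,\ell-C_1b]$.

For (1), take such a run $w=B_{j'}\cdots B_J$ at the right end. On
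$\mathcal R_j$ we have $|y_{j'}|\le e^{\lambda_+\ell'}<q/2$. So once
$B_j,\dots,B_{j'-1}$ are fixed, the congruence leaves at most one
possible value for $y_{j'}=we_1$. Since
$\Psi(w,e_1)\ge(h-2\eps)\ell'$, Lemma \ref{decode} applies.

For (2), take the run $w$ at the left end. On $\mathcal R_j$, every
initial segment $w'$ of $w$ satisfies
$\|w'\|\,\|w'^{-1}\|\le e^{2\lambda_+\ell'+O(b)}$, with an implied
constant depending only on $S$. If $C_1$ is large, it follows that
\[
|w'^{-1}y'-w'^{-1}y_j|\le e^{-b}\,|w'^{-1}y_j|.
\]
By Lemma \ref{chain} and the uniform continuity of $\Psi$, we get
$\Psi(w,w^{-1}y')\ge(h-3\eps)\ell'$. Now use Lemma \ref{decode} again.
\end{proof}

We sort the good words by size. Let $\tau_i=\lfloor N\log|c_i|\rfloor$,
with $\tau_i=0$ if $c_i=0$. The \emph{class} of a good word is
$\tau=\sum_i\tau_i$. There are $O(N^2)$ classes. By Lemma \ref{chain},
\begin{equation}
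\label{size}
|y_j|\asymp\exp\Bigl(\frac1N\sum_{i\ge j}\tau_i\Bigr)\quad\text{on }\mathcal R_j.
\end{equation}
Fix a class $\tau$, and put $X=e^{\tau/N}$. On this class
$|y_1|\asymp X$, and $e^{\lambda_-N}\ll X\ll e^{\lambda_+N}$. Define
\[
p_\tau(m)=\Prob(\text{good, of class }\tau,\ z=m),\qquad
\varphi(\theta)=\sum_{m\in\Z^k}p_\tau(m)e(\theta\cdot m).
\]
All estimates below are uniform in $\tau$.

\section{Fourier estimates via bilinear forms}
\label{minor}

We now assume \eqref{crit}. For $\vartheta\in\R/\Z$ and
$\theta\in(\R/\Z)^k$, put
\[
Q(\vartheta)=\min_{q\ge1}\bigl(q+X\|q\vartheta\|_{\mathbb T}\bigr),\qquad
Q(\theta)=\max_lQ(\theta_l).
\]
By Dirichlet's theorem, $1\le Q(\theta)\le2\sqrt X$.

\begin{theorem}
\label{decay}
There is a $\delta>0$ such that
$|\varphi(\theta)|\lesssim Q(\theta)^{-2k-\delta}$ for all $\theta$.
\end{theorem}

\begin{proof}
Write $Q=Q(\theta)$. We may assume that $Q\ge N$. We cut the word at a
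place depending on $Q$. Let $j$ be least such that $w=B_1\cdots B_{j-1}$
has length $\ell_1$ with $e^{\lambda_-\ell_1}\ge NQ$. Then
$e^{\lambda_-\ell_1}\lesssim Q$, and $\ell_1\le0.6N$ since $\eps$ is
small. Put $Y=e^{\lambda_+\ell_1}$ and $x_l=w^*e_l$, so that
$z_l=\dotprod{x_l}{y_j}$.

Split the expectation defining $\varphi$ according to the word $B_j$ and
the value of $\sum_{i<j}\tau_i$. This sum lies between
$N(\lambda_-\ell_1-1)$ and $N\lambda_+\ell_1$, so there are $\lesssim1$
cases. In each case, the event that the word is good and of class $\tau$
becomes the intersection of an event depending on $B_1,\dots,B_{j-1}$
with one depending on $B_j,\dots,B_J$. The first includes the left
goodness of its blocks, and the second includes $\mathcal R_j$. So
$\varphi(\theta)$ is a sum of $\lesssim1$ expressions
\[
\Sigma=\sum_{x\in(\Z^n)^k}\sum_{y\in\Z^n}\alpha(x)\gamma(y)\,
e\Bigl(\sum_l\theta_l\dotprod{x_l}y\Bigr),
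\]
where $\alpha,\gamma\ge0$ have total mass at most $1$. The function
$\alpha$ is supported where all $|x_l|\le Y$, and
$\alpha\le e^{-(h^*-2\eps)\ell_1}$ by Lemmas \ref{decode} and
\ref{chain}. Also $\gamma(y)\le\Prob(\mathcal R_j,\ y_j=y)$, and by
\eqref{size} the support of $\gamma$ satisfies
\begin{equation}
\label{support}
X/Y\ll|y|\ll X/(NQ).
\end{equation}

Choose $l$ with $Q(\theta_l)=Q$, and apply Cauchy--Schwarz in $x$. In the
variable $x_l$, majorize the box $[-Y,Y]^n$ by a product of Fej\'er
kernels, with Fourier transform supported in $[-1/Y,1/Y]^n$, and use
Poisson summation. Sum trivially over the other $k-1$ vectors. The result
is
\begin{equation}
\label{cs}
|\Sigma|^2\ll e^{-(h^*-2\eps)\ell_1}\,Y^{nk}
\sum_{\|\theta_l(y-y')\|_{\mathbb T}\le1/Y}\gamma(y)\gamma(y').
\end{equation}

Write $\theta_l=a/q+\beta$, where $q$ realizes the minimum $Q$. Then
$(a,q)=1$ and $Q=q(1+X|\beta|)$. For a pair $y,y'$ contributing to
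\eqref{cs}, both $|\beta||y-y'|$ and $1/Y$ are $O(1/(Nq))$, by
\eqref{support}. Thus $a(y-y')/q$ is within $O(1/(Nq))$ of $\Z^n$. This
forces $y\equiv y'\pmod q$, and then $|\beta||y-y'|\ll1/Y$. So
\[
y\equiv y'\pmod q,\qquad X|\beta|\,|y-y'|\ll|y|.
\]
Either $q\ge Q^{1/3}$, or $X|\beta|\gg Q^{2/3}$. We apply the
corresponding part of Lemma \ref{spread}, with
$\ell=(\log Q)/(3\lambda_+)-O(1)$; this is allowed, since
$\ell\le N/6+O(1)$. In both cases the sum in \eqref{cs} is
$\lesssim Q^{-(h-3\eps)/(3\lambda_+)}$. Hence
$|\Sigma|^2\lesssim Q^{-E}$, where
\[
E=\frac{h^*-2\eps-nk\lambda_+}{\lambda_-}+\frac{h-3\eps}{3\lambda_+}.
\]
As $\eps\to0$, this tends to $(h^*+h/3-nk\lambda)/\lambda$, which exceeds
$4k$ by \eqref{crit}.
\end{proof}

\begin{corollary}
\label{lone}
For $Q_0\ge1$ we have
$\int_{Q(\theta)\ge Q_0}|\varphi|\lesssim Q_0^{-\delta}X^{-k}$. In
particular, $p_\tau(m)\lesssim X^{-k}$ for all $m$.
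\end{corollary}

\begin{proof}
The set where $Q(\theta)\le Q$ has measure at most $(2Q^2/X)^k$. Sum over
dyadic ranges of $Q$. For the second claim, take $Q_0=1$.
\end{proof}

\section{Applications of Theorem \ref{decay} to the local limit theorem}
\label{major}

Let $Q_0=N^{C_2}$, with $C_2$ large. The \emph{major arcs} consist of the
points $a/q+\beta$ with
\[
q\le Q_0^k,\qquad a\in(\Z/q\Z)^k,\qquad \gcd(a_1,\dots,a_k,q)=1,\qquad
|\beta|_\infty\le Q_0/X.
\]
They are disjoint, and they contain every $\theta$ with
$Q(\theta)\le Q_0$. Put
\[
\mathfrak s(q)=\frac{\mob(q)}{q^n\prod_{p\mid q}(1-p^{-n})}.
\]
By M\"obius inversion, for $a$ as above $\mathfrak s(q)$ is the mean of
$e(a\cdot z/q)$, where $z$ consists of the first $k$ coordinates of a
uniform primitive vector modulo $q$. This is also the mean over
$\SL(n,\Z/q\Z)$, which acts transitively on these vectors.

\begin{lemma}
\label{arcs}
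On the major arcs,
$\varphi(a/q+\beta)=\mathfrak s(q)\varphi(\beta)+O(e^{-c\sqrt N})$ for
some $c>0$.
\end{lemma}

\begin{proof}
Group consecutive blocks into longer blocks $B'_1,\dots,B'_{J'}$, of
lengths in $[b',2b']$, where $b'=\lfloor\sqrt N\rfloor$. Then
$J'\ge\sqrt N/2$. Define $u'_i,c'_i$ from these blocks as before. The
proof of Lemma \ref{chain} applies to them. So, outside an event of
probability $e^{-c\sqrt N}$,
\[
y_1=c'_1\cdots c'_{J'}\bigl(u'_1+O(e^{-c\sqrt N})\bigr),\qquad
0\le\sum_i\log|c'_i|\le\lambda_+N.
\]
Let $M=e^{\sqrt N/100}$, let $T=\sum_i\lfloor M\log|c_i'|\rfloor$, and
let $\sigma$ be the product of the signs of the $c'_i$. (The conventions
when some $c_i'$ vanishes are irrelevant.) Let $\hat z$ consist of the
first $k$ coordinates of $\sigma e^{T/M}u'_1$. Outside the exceptional
event, on the class $\tau$, we have $|z-\hat z|\ll e^{-c\sqrt N}X$, after
decreasing $c$. So, with an error $O(e^{-c\sqrt N})$ and a smaller $c$,
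\[
\varphi(a/q+\beta)\approx\E[W\,e(a\cdot z/q)],\qquad\varphi(\beta)\approx\E[W],
\]
where
\[
W=1_{\text{good}}\,1_{\sum\tau_i=\tau}\,1_{|T|\le\lambda_+NM}\,e(\beta\cdot\hat z).
\]

Split $W$ according to the $O(NM)$ values of $(T,\sigma)$. For a fixed
value, $e(\beta\cdot\hat z)$ depends only on $B'_1$. The indicator of
goodness is a local weight for the long blocks. Expand the indicator of
the prescribed value of $(\sum\tau_i,T,\sigma)$ in characters of
$\Z\times\Z\times\{\pm1\}$; this writes it as an average of local
weights. Lemma \ref{weights} now gives
\[
\bigl|\E[W\,e(a\cdot z/q)]-\mathfrak s(q)\E[W]\bigr|
\ll NMq^{n^2}(3/4)^{\sqrt N/4}\ll e^{-\sqrt N/100}.\qedhere
\]
\end{proof}

We can now prove the estimate of Theorem C. Put
\[
f_\tau(m)=\int_{|\beta|_\infty\le Q_0/X}\varphi(\beta)e(-\beta\cdot m)\,d\beta,
\]
so that $|f_\tau|\ll(Q_0/X)^k$ and $|\nabla f_\tau|\ll(Q_0/X)^{k+1}$.
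With $a$ restricted as above, we have
\[
\sum_{q\ge1}\mathfrak s(q)\sum_ae(-a\cdot m/q)
=\prod_p\Bigl(1-\frac{p^k1_{p\mid m}-1}{p^n-1}\Bigr)=\Sing(m).
\]
Since $n\ge k+3$, the terms with $q>Q_0^k$ contribute $O(Q_0^{-2k})$.
Apply Fourier inversion, using Lemma \ref{arcs} on the major arcs and
Corollary \ref{lone} elsewhere. For $C_2$ large we get, uniformly in $m$,
\begin{equation}
\label{pointwise}
p_\tau(m)=\Sing(m)f_\tau(m)+O(N^{-A-2}X^{-k}).
\end{equation}

The function $\Sing(m)=\zeta(n)\sum_{d\mid m}\mob(d)d^{k-n}$ is bounded,
and its mean over a cube of side $H$ is $1+O(1/H)$. Suppose that
$I\in\mathcal I$ meets the support of $p_\tau$. Then $I$ lies in a ball
$|m|\ll X$, and $N^C\le H(I)\ll N^{-C}X$. If $C$ is large in terms of
$C_2$, then $f_\tau$ varies by $O(N^{-A-2}X^{-k})$ on $I$. Averaging
\eqref{pointwise} over $I$, we find that for all $m\in I$
\[
p_\tau(m)-\Sing(m)\frac{p_\tau(I)}{|I|}=O(N^{-A-2}X^{-k}).
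\]
On the other cubes the left side vanishes. Now sum over the $O(X^k)$
relevant points $m$, and over the $O(N^2)$ classes. The words which are
not good contribute $O(N^{-A})$, by \eqref{bad}. This proves the estimate
of Theorem C. The assertion about primes is proved in Section
\ref{primes}.

\section{Entropy estimates for elementary matrices}
\label{elementary}

In this section $\mu=\mu_n$, the integer $k$ is fixed, and $n\to\infty$.
Implied constants do not depend on $n$. We show that the rows of a
stationary $k$-frame have a limiting distribution, and use it to build a
decoder.

Represent $V\in\Gr_k$ by an $n\times k$ matrix $\ba$, with rows
$a_1,\dots,a_n\in\R^k$, normalized by $\frac1n\sum a_la_l^*=I$. This
determines $\ba$ up to the action of $O(k)$. The letter
$s=I+\eta E_{ij}$, where $\eta=\pm1$, sends $\ba$ to the normalized matrix
$\ba'$ with rows
\[
a_i'=G^{-1/2}(a_i+\eta a_j),\qquad a_l'=G^{-1/2}a_l\quad(l\ne i),
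\]
where
\[
G=I+\tfrac1n\bigl(a_ja_j^*+\eta(a_ia_j^*+a_ja_i^*)\bigr).
\]
Since $\|s^{\pm1}\|^2<3$, we have $I/3\le G\le3I$. This Markov chain on a
compact space has a stationary measure, which necessarily projects to
$\nu$. From now on $\ba$ has such a stationary law.

\begin{lemma}
\label{fourth}
The quantity $D=\frac1n\sum_l|a_l|^4$ satisfies $\E D=O(1)$.
\end{lemma}

\begin{proof}
Put $v_l=a_l/\sqrt n$, $P_{lj}=\dotprod{v_l}{v_j}$ and $p_l=P_{ll}$. The
matrix $P$ is an orthogonal projection of rank $k$. So $p_l\le1$,
$\sum p_l=k$, $\sum_lP_{lj}^2=p_j$ and $P_{lj}^2\le p_lp_j$. Let
$T=\sum p_l^2=D/n$, and let $T'$ be its value after one step. Writing
$[v,v']=\dotprod{G^{-1}v}{v'}$, we have
\begin{align*}
T'&=\sum_l[v_l,v_l]^2+[v_i+\eta v_j,v_i+\eta v_j]^2-[v_i,v_i]^2\\
&=\sum_l[v_l,v_l]^2+[v_j,v_j]^2
+4\eta[v_i,v_j]\bigl([v_i,v_i]+[v_j,v_j]\bigr)+O(p_ip_j).
\end{align*}
Now $G=G_0+\eta G_1$, with $G_0=I+v_jv_j^*$ and
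$\|G_1\|\le2\sqrt{p_ip_j}$. Hence
$G^{-1}=G_0^{-1}-\eta G_0^{-1}G_1G_0^{-1}+O(p_ip_j)$. On averaging over
$\eta$ the odd terms vanish, and $T'$ becomes $T_j+O(p_ip_j)$, where
\[
T_j=\sum_l\Bigl(p_l-\frac{P_{lj}^2}{1+p_j}\Bigr)^2+\frac{p_j^2}{(1+p_j)^2}.
\]
Using $P_{lj}^4\le P_{lj}^2p_lp_j$ and $p_j^2=\sum_lP_{lj}^2p_j$, we
obtain
\[
\sum_j(T_j-T)\le\sum_{l,j}P_{lj}^2\,\frac{p_j-p_l}{(1+p_j)^2}
-\sum_{l,j}P_{lj}^2\,\frac{p_l}{1+p_j}.
\]
The first sum is at most $0$, as one sees by symmetrizing in $l$ and $j$.
The second is at least $T/2$. So
$\E[T'\mid\ba]\le T-T/(2n)+O(n^{-2})$, and stationarity gives
$\E T=O(1/n)$.
\end{proof}

Let $f$ be the Laplace density on $\R^k$, and $L$ its characteristic
function:
\[
f(x)=\int_0^\infty e^{-t}(2\pi t)^{-k/2}e^{-|x|^2/2t}\,dt,\qquad
L(u)=\frac1{1+|u|^2/2}.
\]
Direct computation gives
\begin{equation}
\label{selfsim}
L^2-L-\tfrac12u\cdot\nabla L=0,\qquad\text{that is,}\qquad
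f-f*f=\tfrac12\dv(xf).
\end{equation}

\begin{lemma}
\label{laplace}
The measures $\frac1{2n}\sum_l(\delta_{a_l}+\delta_{-a_l})$ converge
weakly, in probability, to $f(x)\,dx$.
\end{lemma}

\begin{proof}
The characteristic function is
$\Phi(u)=\frac1n\sum_l\cos\dotprod u{a_l}$. Its first and second
derivatives are bounded, by the normalization. Let $\Delta$ be the change
of $\Phi(u)$ in one step, and put $\varrho=(|a_i|^2+|a_j|^2)/n$. Since
$G^{-1/2}=I-\frac12(G-I)+O(\varrho^2)$, for $|u|\le2R$ we have
\begin{multline*}
\Delta=-\tfrac12\dotprod{(G-I)u}{\nabla\Phi(u)}
+\tfrac1n\bigl(\cos\dotprod u{a_i+\eta a_j}-\cos\dotprod u{a_i}\bigr)\\
+O_R\bigl(\varrho^2+\varrho(|a_i|+|a_j|)/n\bigr).
\end{multline*}
The mean of $G-I$ over the letters is $I/n$, and $D\ge1$. Therefore
\[
n\E[\Delta\mid\ba]=\Phi^2-\Phi-\tfrac12u\cdot\nabla\Phi+O_R(D/n),\qquad
n\E[\Delta^2\mid\ba]=O_R(D/n).
\]
Put $\Theta=\Phi-L$. By \eqref{selfsim}, $n$ times the expected change of
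$\Theta^2$, given $\ba$, equals
\[
2(\Phi+L-1)\Theta^2-\tfrac12u\cdot\nabla(\Theta^2)+O_R(D/n).
\]
Here $\Phi+L-1\le1$. We integrate against
$\omega(u)=|u|^{-k-5}\chi(|u|)$. The smooth cutoff $\chi$ is supported in
$[r_0,2R]$ and equals $1$ on $[2r_0,R]$, where $r_0<1/2<R/2$. It
satisfies $\chi'\ll1/r_0$ on $[r_0,2r_0]$, and $\chi'\le0$ elsewhere.
Note that
\[
\dv(u\omega)=-5\omega+|u|^{-k-4}\chi'(|u|).
\]
The second derivatives of $\Phi$ and $L$ agree at $0$, and
$(\frac1n\sum|a_l|^3)^2\le kD$. So $\Theta^2\ll D|u|^6$ for $|u|\le1$.
Integrating by parts, we see that $n$ times the expected change of
$\int\Theta^2\omega$ is at most
\[
-\tfrac12\int\Theta^2\omega+O(r_0D)+O_{r_0,R}(D/n).
\]
By stationarity and Lemma \ref{fourth},
$\limsup_n\E\int\Theta^2\omega\ll r_0$. As $r_0$ and $R$ are arbitrary,
$\E\int\Theta^2\to0$ on every compact set avoiding $0$. The functions
$\Theta$ are uniformly Lipschitz, so they tend to $0$ locally uniformly,
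in probability. L\'evy's continuity theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $F$ be a bounded continuous function on $\R^k\times\R^k$, invariant
under the diagonal action of $O(k)$. For $W\in\Gr_k$ represented by
$\ba$, and $s=I+\eta E_{ij}$, define a decoder by
\[
r(s,W)=\mu(s)\,e^{F(a_i,\eta a_j)}/Z(W),
\]
where $Z(W)$ is the normalizing factor. Then
\[
\bar\Psi_r=\E F(a_i',\eta a_j')-\int\log Z\,d\nu.
\]
Let $\xi,\xi'$ be independent with density $f$. By Lemma \ref{laplace}
and the invariance of $F$ under $-I$, the factor $Z$ tends to
$\E e^{F(\xi,\xi')}$ in probability. Since $G\to I$ in probability, the
first term tends to $\E F(\xi+\xi',\xi')$. Hence
\[
\liminf_nh_k(\mu_n)\ge\E F(\xi+\xi',\xi')-\log\E e^{F(\xi,\xi')}.
\]
By the Donsker--Varadhan formula \cite[Lemma 1.4.3]{de}, the supremum of
the right side over all bounded continuous $F$ is the relative entropy of
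$(\xi+\xi',\xi')$ with respect to $(\xi,\xi')$. The right side is concave
in $F$, so averaging over $O(k)$ shows that invariant $F$ suffice. The
two densities are $f(x-y)f(y)$ and $f(x)f(y)$. By \eqref{selfsim}, the
relative entropy is
\[
\int(f-f*f)\log f=\frac12\int\dv(xf)\log f=-\frac12\int x\cdot\nabla f=\frac k2.
\]
The integrations by parts are justified because $f$ and $|x||\nabla f|$
decay exponentially and are $O(|x|^{1/2-k})$ near $0$, while
$|\log f|\ll1+|x|+|\log|x||$.

Finally, $\E|sv|^2=(1+1/n)|v|^2$ for every $v\in\R^n$, so
$\lambda\le1/(2n)$ by Jensen's inequality. Together with \eqref{upper},
this gives $n\lambda\to1/2$. The left side of \eqref{crit} is therefore
at least $k/2+1/6-o(1)$, and the right side tends to $k/2$.
\end{proof}

\section{Applications to primality}
\label{primes}

Let $\mu$ satisfy the hypotheses of Theorem C. The local limit theorem
reduces questions about $z$ to questions about integer points in cubes.
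For these we quote two results of Matom\"aki, Shao, Tao and
Ter\"av\"ainen \cite[Theorems 1.7 and 1.1(i)]{mstt}; the first is the
short interval form of the Green--Tao--Ziegler theorem. Suppose that
$X_0^{0.7}\le H\le X_0^{0.8}$, and let $\Lambda$ be the von Mangoldt
function.
\begin{enumerate}
\item Let $\psi_1,\dots,\psi_t$ be fixed forms as in Theorem B. Let $I$
be a cube of side $H$, at distance $O(X_0)$ from the origin, on which no
$\psi_i$ vanishes or changes sign. Then, uniformly in $I$,
\[
\sum_{m\in I}\prod_i\Lambda(|\psi_i(m)|)=\Bigl(\prod_p\beta_p+o(1)\Bigr)|I|.
\]
(To match the statement in \cite{mstt}, translate $I$ to
$(X_0,X_0+H]^k$, and change the signs of the forms.)
\item The sum of $\mob$ over any arithmetic progression contained in
$(X_0,X_0+H]$ is $O_A(H(\log X_0)^{-A})$, for every $A$.
\end{enumerate}
For the coordinate forms, (1) is just the prime number theorem in short
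intervals.

\subsection{Prime values}
\label{values}

Take $A=t+1$, and let $\eps>0$ be small. Call $m\in\Z^k$ \emph{regular}
if
\[
|m|\le e^{(\lambda+3\eps)N},\qquad
|\psi_i(m)|\ge e^{(\lambda-3\eps)N}\quad\text{for all }i.
\]
For each class $\tau$, the support of $p_\tau$ lies in a ball
$|m|\ll X$, which contains $O(e^{-\eps N}X^k)$ irregular points. By
Corollary \ref{lone} and \eqref{bad}, the vector $z$ is regular with
probability $1-O(N^{-A})$.

Partition $\Z^k$ into cubes of side $H=\lfloor e^{3\lambda N/4}\rfloor$,
and let $\mathcal I$ consist of those which contain a regular point.
Theorem C applies to $\mathcal I$. On each $I\in\mathcal I$, every
$\psi_i$ has constant sign, and $\log|\psi_i|=(\lambda+O(\eps))N$. Apply
(1) with $X_0=\lfloor e^{(\lambda+4\eps)N}\rfloor$. Proper prime powers
account for only $O(H^{k-1}X_0^{1/2})$ points of $I$, which is
negligible. So the proportion of $m\in I$ at which all $|\psi_i(m)|$ are
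prime is
\[
\frac{\prod_p\beta_p+O(\eps)+o(1)}{(\lambda N)^t}.
\]
At such a point, the only prime which can divide $m$ is $|\psi_1(m)|$,
and hence $\Sing(m)=\zeta(n)+o(1)$. Theorem C now gives
\[
\Prob\bigl(\text{all }|\psi_i(z)|\text{ are prime}\bigr)
=\frac{\zeta(n)\prod_p\beta_p+O(\eps)+o(1)}{(\lambda N)^t}+O(N^{-t-1}).
\]
Let $\eps\to0$. For the coordinate forms every $\beta_p$ equals $1$. This
completes the proof of Theorem C and, by Theorem D, that of Theorem B.

\subsection{The M\"obius function}

\begin{corollary}
Under the hypotheses of Theorem C with $k=1$, and in particular for
$\mu_n$ with $n\ge n_0(1)$, we have $\E\,\mob(|z_1|)=O(N^{-A})$ for every
$A$. (Here $\mob(0)=0$.)
\end{corollary}

\begin{proof}
Use the intervals $\mathcal I$ of Section \ref{values}, with
$\psi_1(m)=m$ and the given $A$. Write
$\Sing(m)=\zeta(n)\sum_{d\mid m}\mob(d)d^{1-n}$, and apply (2) to the
multiples of each $d$. Since $\sum d^{1-n}$ converges,
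$\sum_{m\in I}\Sing(m)\mob(|m|)=O(|I|N^{-A})$. Now apply Theorem C.
\end{proof}

\subsection{Remarks}

The threshold $n_0(k)$ does not depend on the linear forms. For example,
in one fixed dimension and for every $t\ge2$, all the terms of the
progression $z_1,z_1+z_2,\dots,z_1+(t-1)z_2$ are prime, up to sign, with
probability of order $N^{-t}$.

We have not computed $n_0(k)$. By \eqref{upper}, the condition
\eqref{crit} forces $n>12k$, so small dimensions are beyond this
argument. Theorem C does not require $S$ to generate a subgroup of finite
index, but we have verified \eqref{crit} only for the elementary walks.

The proof uses the fact that $k$ rows of the walk carry almost as much
entropy as their size permits. For elementary matrices and large $n$ the
whole matrix does not: a step has entropy $O(\log n)$, while the
logarithm of the number of matrices in $\SL(n,\Z)$ of norm at most
$e^{\lambda N}$ is about $nN/2$. For this reason the argument does not
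reach the trace, or the other coefficients of the characteristic
polynomial.

\begin{thebibliography}{99}

\bibitem{bq} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive
groups}, Springer, 2016.

\bibitem{bflm} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes,
Stationary measures and equidistribution for orbits of nonabelian
semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{bgs} J. Bourgain, A. Gamburd and P. Sarnak, Affine linear sieve,
expanders, and sum-product, \emph{Invent. Math.} 179 (2010).

\bibitem{bk1} J. Bourgain and A. Kontorovich, On representations of
integers in thin subgroups of $\SL_2(\Z)$, \emph{Geom. Funct. Anal.} 20
(2010).

\bibitem{bk2} J. Bourgain and A. Kontorovich, On Zaremba's conjecture,
\emph{Ann. of Math.} 180 (2014).

\bibitem{bv} J. Bourgain and P. Varj\'u, Expansion in $\SL_d(\Z/q\Z)$,
$q$ arbitrary, \emph{Invent. Math.} 188 (2012).

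\bibitem{de} P. Dupuis and R. Ellis, \emph{A weak convergence approach to
the theory of large deviations}, Wiley, 1997.

\bibitem{gtw} E. Gabetta, G. Toscani and B. Wennberg, Metrics for
probability distributions and the trend to equilibrium for solutions of
the Boltzmann equation, \emph{J. Stat. Phys.} 81 (1995).

\bibitem{gs} M. Goldstein and W. Schlag, H\"older continuity of the
integrated density of states for quasi-periodic Schr\"odinger equations
and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154
(2001).

\bibitem{gqx} I. Grama, J.-F. Quint and H. Xiao, Local limit theorem for
the operator norm of products of random matrices, arXiv:2607.19873.

\bibitem{kowbook} E. Kowalski, \emph{The large sieve and its
applications}, Cambridge University Press, 2008.

\bibitem{kowsurvey} E. Kowalski, Sieve in discrete groups, especially
sparse, in \emph{Thin groups and superstrong approximation}, MSRI Publ.
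61; arXiv:1207.7051.

\bibitem{mstt} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen,
Higher uniformity of arithmetic functions in short intervals I. All
intervals, \emph{Forum Math. Pi} 11 (2023); arXiv:2204.03754.

\bibitem{maynard} J. Maynard, Primes with restricted digits,
\emph{Invent. Math.} 217 (2019).

\bibitem{mckean} H. P. McKean, Speed of approach to equilibrium for Kac's
caricature of a Maxwellian gas, \emph{Arch. Rational Mech. Anal.} 21
(1966).

\bibitem{ns} A. Nevo and P. Sarnak, Prime and almost prime integral
points on principal homogeneous spaces, \emph{Acta Math.} 205 (2010).

\bibitem{rivin} I. Rivin, Walks on graphs and lattices -- effective
bounds and applications, arXiv:math/0703533.

\bibitem{rirred} I. Rivin, Walks on groups, counting reducible matrices,
polynomials, and surface and free group automorphisms, \emph{Duke Math.
J.} 142 (2008).

\bibitem{sgs} A. Salehi Golsefidy and P. Sarnak, The affine sieve,
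\emph{J. Amer. Math. Soc.} 26 (2013).

\end{thebibliography}
\end{document}
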